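\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[hmargin=3.2cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{MainTheorem}{Theorem}
\renewcommand{\theMainTheorem}{\Alph{MainTheorem}}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\I}{\mathrm{I}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}

\title[The Sixth Busemann--Petty Problem]{$L_p$-Intersection Bodies and the Sixth Busemann--Petty Problem in High Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The sixth problem of Busemann and Petty (1956) asks whether, among origin-symmetric convex bodies of given volume, ellipsoids minimize the volume of the largest inscribed cone over a central hyperplane section. An affirmative answer is given in all sufficiently high dimensions, with ellipsoids as the only minimizers. More generally, it is shown that in high dimensions a normalized real or complex $L_p$-intersection body of a convex body is contained in the polar body only in the case of ellipsoids. A stability estimate with polynomial dependence on the dimension is also obtained.
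\end{abstract}

\maketitle

\section{Introduction}

Let $K\subseteq\RR^n$ be an origin-symmetric convex body with non-empty interior, support function $h_K$, radial function $\rho_K$ and polar body $K^\circ$. Its intersection body $\I K$, introduced by Lutwak~\cite{Lutwak1988}, is given by
\[
\rho_{\I K}(u)=V_{n-1}(K\cap u^\perp),\qquad u\in\Sp^{n-1},
\]
where $V_i$ is $i$-dimensional volume. We write $\kappa_i=V_i(B^i)$ for the volume of the Euclidean unit ball. The largest cone in $K$ with base $K\cap u^\perp$ has volume
\begin{equation}\label{eq:cone}
V(K,u)=\tfrac1n\,h_K(u)\,V_{n-1}(K\cap u^\perp).
\end{equation}

Two of the ten problems of Busemann and Petty~\cite{BP} concern this function. The fifth asks whether, for $n\ge3$, it is constant only for ellipsoids. This was confirmed near the ball by Alfonseca, Nazarov, Ryabogin and Yaskin~\cite{ANRY}, and a computer-assisted solution in all dimensions was very recently given by Shao~\cite{Shao5}. The sixth problem asks whether the affine invariant $\max_u V(K,u)/V_n(K)$ is minimized by ellipsoids. In Minkowski geometry, this is the question whether the unit ball of a normed space can lie in the interior of its normalized Busemann isoperimetrix (see \cite{Thompson,MM}, and \cite{Lutwak1993} for a related minimax inequality). For $n=2$, the answer follows from the Blaschke--Santal\'o inequality. The case $n=3$ was settled in 2026 by Ryabogin, Tatarko, Yaskin and Zvavitch~\cite{RTYZ}. To our knowledge, the problem has remained open in every dimension $n\ge4$.

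Our first main result solves it in all but finitely many dimensions.

\begin{MainTheorem}\label{mthm:BP6}
There exists $n_0$ such that, for $n\ge n_0$, every origin-symmetric convex body $K\subseteq\RR^n$ satisfies
\[
\max_{u\in\Sp^{n-1}}h_K(u)\,V_{n-1}(K\cap u^\perp)\ \ge\ \frac{\kappa_{n-1}}{\kappa_n}\,V_n(K),
\]
with equality if and only if $K$ is an ellipsoid.
\end{MainTheorem}

The intersection body is the limit case $p=-1$ of the $L_p$-intersection bodies,
\[
\rho_{\I_pK}(u)^{-p}=\int_K|\langle x,u\rangle|^p\,dx,\qquad 0\ne p>-1,
\]
which for $p\ge1$ are polar $L_p$-centroid bodies (see \cite{LZ,Haberl,Berck,APPS}). For $n=2m$ and $\RR^n=\CC^m$, Ellmeyer and Hofst\"atter~\cite{EH} introduced the complex $L_p$-intersection bodies
\[
\rho_{\I_{\Omega,p}K}(u)^{-p}=\int_Kh_\Omega(x\cdot u)^p\,dx,\qquad 0\ne p>-2.
\]
Here $x\cdot u$ is the Hermitian inner product and $\Omega\subseteq\CC$ is a convex body with the origin in its interior. They showed that the limit case $p=-2$ is the complex intersection body $\I_cK$ of Koldobsky, Paouris and Zymonopoulou~\cite{KPZ}. For $\Sp^1$-invariant $K$, it is defined by $\pi\rho_{\I_cK}(u)^2=V_{n-2}(\{x\in K:x\cdot u=0\})$.

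In order to compare these bodies with $K^\circ$, we rescale them.

\begin{definition}
Let $\Phi$ be one of the operators $\I_p$, $\I$, $\I_{\Omega,p}$, $\I_c$, where $p=-1$ for $\I$ and $p=-2$ for $\I_c$. An origin-symmetric convex body $K\subseteq\RR^n$ is called \emph{admissible} if $\Phi$ is a real operator, or if $\Phi$ is a complex operator and $K$ is $\Sp^1$-invariant. For admissible $K$, we set
\[
\widehat\Phi K=\frac1r\Big(\frac{V_n(K)}{\kappa_n}\Big)^{1/p}\,\Phi K,
\]
where $r$ is the radius of the ball $\Phi B^n$.
\end{definition}

\noindent Every admissible ellipsoid $E$ satisfies $\widehat\Phi E=E^\circ$. Theorem~\ref{mthm:BP6} is the case $\Phi=\I$ of our second main result.

\begin{MainTheorem}\label{mthm:incl}
Suppose that $-2\le p<2$ is non-zero. There exists $n_0(p)$ such that, for $n\ge n_0(p)$ and admissible $K\subseteq\RR^n$, the inclusion $\widehat\Phi K\subseteq K^\circ$ holds if and only if $K$ is an ellipsoid.
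\end{MainTheorem}

\noindent For the complex operators, this characterizes Hermitian ellipsoids. For $p=1$, it says that in high dimensions only ellipsoids are contained in their normalized centroid bodies.

Both theorems follow from a quantitative statement. Let $E_K$ be the centered ellipsoid whose uniform distribution has the same covariance as that of $K$, and put $\delta(K)=V_n(K\triangle E_K)/V_n(E_K)$.

\begin{MainTheorem}\label{mthm:stab}
Suppose that $-2\le p<2$ is non-zero. There exist $n_0(p)$ and $c_p>0$ such that, for $n\ge n_0(p)$ and admissible $K\subseteq\RR^n$,
\[
\max_{u\in\Sp^{n-1}}h_K(u)\,\rho_{\widehat\Phi K}(u)\ \ge\ 1+\frac{c_p\,\delta(K)^2}{n^2\log n}.
\]
\end{MainTheorem}

The idea of the proof is to put $K$ in isotropic position and to average over $u$ with respect to a weighted cone measure of $K$ itself. This produces a quadratic form whose multipliers alternate in sign. Degree two is almost removed by isotropy, and degree four has the favourable sign. The first harmful term thus has degree six, and the total loss is at most $n^{-2}$, up to logarithms. It has to be outweighed by the gap between $h_K$ and $\rho_K$. Since this gap can be arbitrarily small, we estimate both the loss and the gap in terms of a single quantity, which measures the fluctuation of $\rho_K$.

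The estimate of the quadratic form is a one-sided local limit theorem for the inner product of two independent random directions. The corresponding central limit theorem for log-concave vectors was studied by Jiang, Lee and Vempala~\cite{JLV}. The signs of the multipliers, the density $\exp(-\|x\|_K^2/2)$ and bounds for harmonic moments are also used in Shao's work~\cite{Shao5,Shao8} on the fifth and eighth problems, where an equation is available in place of our inclusion. Our two main external tools are Klartag's bound for the Poincar\'e constant~\cite{Klartag} and the slicing theorem of Klartag and Lehec~\cite{KL}. No computer calculations are needed. The value of $n_0$ given by the proof is very large, and the dimensions $4\le n<n_0$ remain open.

\section{Basic Properties of Normalized $L_p$-Intersection Bodies}\label{sec:basic}

In this section, we fix a position of $K$ and derive an integral inequality from the inclusion $\widehat\Phi K\subseteq(1+\varepsilon)K^\circ$. For background on spherical harmonics, we refer to \cite{Groemer,Koldobsky}.

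Throughout, $p\in[-2,2)\setminus\{0\}$ is fixed and $n$ is sufficiently large in terms of $p$. The letters $c,C$ denote positive constants that depend only on $p$ and may change from line to line. We write $a\lesssim b$ for $a\le C(\log n)^Cb$. Norms $\|\cdot\|_q$ of functions on $\Sp^{n-1}$ refer to the uniform probability measure $\sigma$. The orthogonal projection onto the spherical harmonics of degree $l$ is denoted by $\pi_l$. The dimension $d_l$ of this space satisfies $(n/l)^l\le d_l\le n^l$ for $1\le l\le n$. Finally, $G,G'$ are independent standard Gaussian vectors in $\RR^n$.

For admissible $K$, we abbreviate $\rho=\rho_K$ and $h=h_K$, and set
\[
Z=\int\rho^n\,d\sigma=\frac{V_n(K)}{\kappa_n},\qquad d\mu=\frac{\rho^n}{Z}\,d\sigma,\qquad g=\frac{\rho^{n+p}}{Z},\qquad N=\frac1{\rho_{\widehat\Phi K}}.
\]
Thus $\mu$ is a probability measure and $g\,d\sigma=\rho^p\,d\mu$.

\subsection{Multipliers}
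For even $l\ge2$, let
\begin{equation}\label{eq:tau}
\tau_l=(-1)^{l/2}\,\frac{(2-p)(4-p)\cdots(l-2-p)}{(n+p)(n+p+2)\cdots(n+p+l-2)},
\end{equation}
where the numerator is $1$ for $l=2$. Since $p<2$, the number $\tau_l$ is negative exactly for $l\equiv2\pmod4$. Moreover, $|\tau_l|$ decreases with $l$, and $|\tau_l|\le(2l/n)^{l/2}$. For even $f,f'\in L_2(\sigma)$, we define
\[
Q(f,f')=\sum_{l=2,4,\dots}\tau_l\int\pi_lf\;\pi_lf'\,d\sigma,\qquad Q(f)=Q(f,f).
\]

\begin{lemma}\label{lem:mult}
If $K$ is admissible, then
\[
\frac1p\int gN^p\,d\sigma=\frac1p\Big(\int\rho^p\,d\mu\Big)^2-Q(g).
\]
\end{lemma}
\begin{proof}
By polar coordinates, $N^p=Tg$. According to the choice of $\Phi$, here $T$ is the $L_p$-cosine transform, the spherical Radon transform, the transform with kernel $h_\Omega(v\cdot u)^p$, or the complex spherical Radon transform, in each case normalized by $T1=1$. In the real cases, it is classical that $T$ acts on harmonics of degree $2k$ as multiplication by
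\[
\prod_{j=0}^{k-1}\frac{p-2j}{n+p+2j}
\]
(see, e.g., \cite{Koldobsky,Haberl}). In the complex cases, $g$ is $\Sp^1$-invariant, so $\pi_{2k}g$ has bi-degree $(k,k)$. On this space, the formulas of \cite[Sec.~3.2]{EH} give the same product. It equals $-p\tau_{2k}$ for $k\ge1$, and Parseval's identity yields the claim.
\end{proof}

\subsection{Isotropic position}
Let $X$ be a random vector with the even log-concave density $(2\pi)^{-n/2}Z^{-1}\exp(-\|x\|_K^2/2)$. In polar coordinates,
\begin{equation}\label{eq:polar}
X=R\,\rho(\Theta)\,\Theta,
\end{equation}
where $R=\|X\|_K$ has the law of $|G|$, and $\Theta$ is independent of $R$ and has law $\mu$. We call $K$ \emph{isotropic} if $X$ has identity covariance. Equivalently, $E_K=B^n$. In this case $\int\rho^2d\mu=1$. Since $\int\rho^{-n}d\mu=1/Z$, Jensen's inequality then gives
\begin{equation}\label{eq:Z}
Z\le1,\qquad\text{and hence}\qquad\delta(K)=\int|\rho^n-1|\,d\sigma\le2.
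\end{equation}

The body $\widehat\Phi K$ transforms in the same way as $K^\circ$ under invertible linear maps (complex linear maps in the complex cases). If $K$ is $\Sp^1$-invariant, then the covariance of $X$ is complex linear. Therefore, it suffices to prove Theorem~\ref{mthm:stab} for isotropic $K$. We will use the following two results.

\begin{theorem}[\cite{Klartag,KL}]\label{thm:tools}
There is a universal constant $C$ with the following property. If $X$ is a log-concave random vector in $\RR^n$, $n\ge2$, with mean zero and identity covariance, then the density of $X$ is bounded by $C^n$, and
\begin{equation}\label{eq:poincare}
\Var F(X)\le P\;\EE|\nabla F(X)|^2,\qquad P=C\log n\ge1,
\end{equation}
for every locally Lipschitz function $F$ with $\EE F(X)^2<\infty$.
\end{theorem}

\noindent The logarithm in \eqref{eq:poincare} has recently been removed (see \cite{BKL}), but we do not need this.

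\medskip
\emph{From now until the end of Section~\ref{sec:harm}, we assume that $K$ is admissible and isotropic and that}
\begin{equation}\label{eq:hyp}
h\le(1+\varepsilon)N\quad\text{on }\Sp^{n-1},\qquad\text{for some }\varepsilon\in[0,1].
\end{equation}

\begin{lemma}\label{lem:apriori}
We have $n^{-1/2}\le\rho\le h\le C$ and $g\le C^n$, as well as
\begin{equation}\label{eq:conc}
\mu\big(|\rho-1|>n^{-1/4}\big)\le\exp(-n^{1/5}).
\end{equation}
In particular, $\rho^{2p}\le Cn^2$, $\int\rho^{2p}d\mu\le C$ and $\|g\|_1\le C$.
\end{lemma}
\begin{proof}
For a unit vector $u$, we have $1=\EE\langle X,u\rangle^2\le h(u)^2\,\EE R^2=nh(u)^2$. Hence $\min\rho=\min h\ge n^{-1/2}$.

Put $X_u=\langle X,u\rangle$ in the real cases and $X_u=X\cdot u$ in the complex cases, and define $G_u$ likewise. For $\Phi=\I_p$ or $\I_{\Omega,p}$, formula \eqref{eq:polar} gives $N(u)^p=\EE|X_u|^p/\EE|G_u|^p$. (In the complex case, $\Sp^1$-invariance allows us to replace $h_\Omega^p$ by a multiple of $|\cdot|^p$.) Thus $N\le C$ by Jensen's inequality. For $\Phi=\I$ or $\I_c$, the number $N(u)^p$ is the ratio of the densities of $X_u$ and $G_u$ at the origin. The density of $X_u$ is even and log-concave, so it is maximal at the origin, and its maximum is at least $c$ by Chebyshev's inequality. As $p<0$, we again get $N\le C$. Now \eqref{eq:hyp} gives $h\le C$. Theorem~\ref{thm:tools} gives $1/Z\le C^n$, and hence $g\le C^n$.

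By \eqref{eq:poincare}, $|\EE|X|-\sqrt n|\le\sqrt P$. A Poincar\'e inequality implies exponential concentration~\cite{GM}, so the event $||X|-\sqrt n|>t$ has probability at most $Ce^{-ct/\sqrt P}$. The same bound holds for $R$. Since $\rho(\Theta)=|X|/R$, the choice $t=n^{1/4}/3$ proves \eqref{eq:conc}.
\end{proof}

We can now state the integral inequality. Let
\[
\Gamma=\int\rho^2(h^2-\rho^2)\,d\mu\ge0,\qquad v=\int\big((\rho^p-1)^2+(\rho^2-1)^2\big)\,d\mu.
\]

\begin{proposition}\label{prop:basic}
We have $c\,\Gamma\le C(\varepsilon+v)-Q(g)$.
\end{proposition}
\begin{proof}
The function $t\mapsto t^p/p$ is increasing, so \eqref{eq:hyp} implies $N^p/p\ge h^p/p-C\varepsilon h^p$. We integrate this against $g\,d\sigma=\rho^pd\mu$. By Lemma~\ref{lem:apriori}, $\int\rho^ph^pd\mu\le C$, where we use $h^p\le\rho^p$ if $p<0$. Lemma~\ref{lem:mult} therefore gives
\[
\int\rho^p\,\frac{h^p-\rho^p}{p}\,d\mu\le C\varepsilon-\frac1p\Var_\mu(\rho^p)-Q(g).
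\]
The variance is at most $v$. Since $p<2$ and $\rho\le h\le C$, the integrand on the left satisfies
\[
\rho^p\int_\rho^ht^{p-1}\,dt\ge c\,\rho^2\int_\rho^h2t\,dt=c\,\rho^2(h^2-\rho^2).\qedhere
\]
\end{proof}

\section{Fluctuations of the Radial Function}\label{sec:fluct}

In this section, we introduce the quantity with which all terms in Proposition~\ref{prop:basic} will be compared. Let $\Lambda(t)=\min\{t^2,|t|\}$ and
\[
\xi=n(\rho^2-1),\qquad D=\int\Lambda(\xi)\,d\mu+\min\Big\{1,\int\xi_+^2\,d\mu\Big\}.
\]
Note that $\mu(|\xi|>1)\le D$. We first bound $D$ by the gap $\Gamma$. The argument applies the Poincar\'e inequality to a sup-convolution, in the spirit of Bobkov, Gentil and Ledoux~\cite{BGL}.

\begin{proposition}\label{prop:gain}
We have $D\le C\,n\log n\,(\Gamma+v)$.
\end{proposition}
\begin{proof}
For $x\in\RR^n$, let $\varphi(x)=\frac12(|x|^2-\|x\|_K^2)$ and
\begin{align*}
\psi(x)&=\sup_y\big(\varphi(y)-|x-y|^2\big),\\
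\chi(x)&=\sup_y\big(\varphi(y)-\tfrac12|x-y|^2\big)=\tfrac12\big(h_K(x)^2-|x|^2\big).
\end{align*}
Then $\varphi\le\psi\le\chi$. The function $\psi(x)+|x|^2$ is the Legendre transform of the strongly convex function $\frac12(|y|^2+\|y\|_K^2)$, evaluated at $2x$. Hence the supremum defining $\psi(x)$ is attained at a unique point $y$, and $\psi$ is $C^1$ with $\nabla\psi(x)=2(y-x)$. Using this $y$ in the definition of $\chi(x)$, we obtain
\begin{equation}\label{eq:grad}
\chi-\psi\ge\tfrac18|\nabla\psi|^2.
\end{equation}

Put $\Delta=\EE(\chi-\varphi)(X)$. By \eqref{eq:polar},
\[
\Delta=\frac n2\int(\rho^2h^2-2\rho^2+1)\,d\mu\le\frac n2(\Gamma+v).
\]
In the rest of the proof, $\varphi$ and $\psi$ are evaluated at $X$. Isotropy gives $\EE\varphi=0$, so $0\le\EE\psi=\EE(\psi-\varphi)\le\Delta$. By \eqref{eq:poincare} and \eqref{eq:grad}, $\Var\psi\le8P\Delta$. We write $\varphi=(\psi-\EE\psi)+(\EE\psi-(\psi-\varphi))$ and use $\Lambda(a+b)\le4a^2+2|b|$. Together with $\varphi\le\psi$, this yields
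\[
\EE\Lambda(\varphi)\le32P\Delta+4\Delta,\qquad\EE\varphi_+^2\le\EE\psi^2\le8P\Delta+\Delta^2.
\]
Finally, $\varphi=R^2\xi(\Theta)/(2n)$. The event $R^2\ge n/2$ is independent of $\Theta$ and has probability at least $1/2$. Thus $\int\Lambda(\xi)d\mu\le CP\Delta$ and $\int\xi_+^2d\mu\le C(P\Delta+\Delta^2)$. Distinguishing the cases $\Delta\le1$ and $\Delta>1$, we conclude that $D\le CP\Delta$.
\end{proof}

Next, we show that $\mu$ cannot be far from $\sigma$ when $D$ is small. We split
\[
g=g_1+g_2,\qquad g_1=g\,\mathbf 1_{\{\xi\le1\}},\qquad g_2=g\,\mathbf 1_{\{\xi>1\}}.
\]
Since $\rho^2=1+\xi/n$ and $\rho\le C$, we have
\begin{equation}\label{eq:g12}
\|g_1\|_\infty\le C/Z,\qquad\|g_2\|_1\le CD.
\end{equation}

\begin{lemma}\label{lem:overlap}
If $D\le1/2$, then
\begin{equation}\label{eq:overlap}
\log(1/Z)\le C+C(nD)^2\qquad\text{and}\qquad\sigma(|\xi|>1)\le CnD.
\end{equation}
If $D\le1/n$, then $\|g_1-1/Z\|_2^2\le CnD$. In all cases, $\delta(K)^2\le CnD$.
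\end{lemma}
\begin{proof}
Suppose that $D\le1/2$, and let $a=\sigma(\xi\ge-1)$ and $b=\sigma(\xi\ge-2)$. We have $\rho^n\le C$ on $\{\xi\le1\}$ and $\rho^n\ge c$ on $\{\xi\ge-2\}$. Since $\mu(|\xi|>1)\le D\le1/2$, it follows that
\begin{equation}\label{eq:ab}
cZ\le a\le b\le CZ,\qquad b-a\le CZD,\qquad\sigma(|\xi|>1)\le1-b+CD.
\end{equation}
If $a=1$, this already gives \eqref{eq:overlap}, so assume that $a<1$.

By Lemma~\ref{lem:apriori}, the norm $1/\rho=(1+\xi/n)^{-1/2}$ is $\sqrt n$-Lipschitz. Hence $\{\xi\ge-2\}$ contains all points within geodesic distance $\frac12n^{-3/2}$ of $\{\xi\ge-1\}$. Let $\Psi$ be the standard normal distribution function. The Gaussian form of the spherical isoperimetric inequality~\cite{BL} states that the $r$-neighbourhood of a set of measure $a$ has measure at least $\Psi(\Psi^{-1}(a)+r\sqrt{n-2})$. Therefore,
\[
b\ge\Psi\Big(\Psi^{-1}(a)+\frac1{4n}\Big).
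\]
By the mean value theorem, $\Psi'(\Psi^{-1}(t))\le4n(b-a)$ for some $t\in[a,b]$. With $t_*=\min\{t,1-t\}$, the standard estimate $\Psi'(\Psi^{-1}(t))\ge ct_*\sqrt{\log(1/t_*)}$ gives
\[
t_*\sqrt{\log(1/t_*)}\le CnDZ.
\]
If $t\le1/2$, then $cZ\le t_*\le CZ$, so $\log2\le\log(1/t_*)\le C(nD)^2$. This proves the first inequality in \eqref{eq:overlap}, and the second one holds because $nD\ge c$. If $t>1/2$, then $Z\ge c$ and $1-b\le t_*\le CnD$, so \eqref{eq:overlap} follows from \eqref{eq:ab}.

Now let $D\le1/n$. Then $c\le Z\le1$ by \eqref{eq:overlap}. On $\{|\xi|\le1\}$, we have $|g_1-1/Z|\le C|\xi|$, $|\rho^n-1|\le C|\xi|$ and $d\sigma\le C\,d\mu$. Hence
\begin{align*}
\|g_1-1/Z\|_2^2&\le CD+C\sigma(|\xi|>1)\le CnD,\\
\delta(K)&\le C\sqrt D+\sigma(|\xi|>1)+Z\mu(|\xi|>1)\le C\sqrt{nD}.
\end{align*}
For $D>1/n$, the bound on $\delta(K)$ follows from \eqref{eq:Z}.
\end{proof}

\begin{lemma}\label{lem:v}
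We have $v\le Cn^{-5/4}D$.
\end{lemma}
\begin{proof}
The integrand defining $v$ is at most $Cn^2$ everywhere, and at most $C\xi^2/n^2$ where $\rho\ge1/2$. On $\{|\rho-1|\le n^{-1/4}\}$ we have $\xi^2\le Cn^{3/4}\Lambda(\xi)$, so this set contributes at most $Cn^{-5/4}D$. If $D\ge1/n$, then by \eqref{eq:conc} its complement contributes at most $Cn^3\exp(-n^{1/5})D$.

Suppose that $D<1/n$. Then $\int\xi_+^2d\mu\le D$, so $\{\rho>1\}$ contributes at most $CD/n^2$. Moreover, by \eqref{eq:overlap},
\[
\mu\big(\rho<1-n^{-1/4}\big)\le Z^{-1}\exp(-n^{3/4})\,\sigma(|\xi|>1)\le Cn\exp(-n^{3/4})\,D,
\]
which takes care of the remaining set.
\end{proof}

\section{Spherical Harmonics and the Quadratic Form}\label{sec:harm}

The goal of this section is a lower bound for $Q(g)$ in terms of $D$. Let $L$ be the smallest even integer with $L\ge(\log n)^3$. Degrees up to $L$ are treated with the Poincar\'e inequality. For the higher degrees, we use the Fourier transform in order to retain the cancellation between them.

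\subsection{Low degrees}

\begin{lemma}\label{lem:moments}
Suppose that $2\le l\le L$, and let $Y$ be a spherical harmonic of degree $l$ with $\|Y\|_2=1$. Then
\[
\int(1+\rho^{2p})\,Y^2\,d\mu\le M_l,\qquad\text{where }M_l=(Cl\log n)^l\,n^{\lfloor l/4\rfloor}.
\]
\end{lemma}
\begin{proof}
For $j\ge0$, let $w_j$ be the least number such that $\EE H(X)^2\le w_j|\nabla^jH|^2$ for all harmonic polynomials $H$ that are homogeneous of degree $j$. Here $|\nabla^jH|$ is the Hilbert--Schmidt norm of the constant tensor of $j$-th derivatives. We claim that
\begin{equation}\label{eq:wj}
w_j\le(2P)^j\,n^{\lfloor j/4\rfloor}.
\end{equation}
Clearly, $w_0=1$. Let $j\ge1$ and $|\nabla^jH|=1$. Derivatives of $H$ are harmonic, so $\EE|\nabla^iH(X)|^2\le w_{j-i}$ for $i\le j$. By \eqref{eq:poincare},
\[
\EE H(X)^2\le(\EE H(X))^2+Pw_{j-1}.
\]
The mean vanishes for odd $j$ by symmetry, and for $j=2$ by isotropy.

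For even $j\ge4$, put $A=\EE\nabla^2H(X)$ and $W(x)=\nabla H(x)-Ax$. Then $\tr A=0$, $\EE W(X)=0$ and $\EE\nabla W(X)=0$. Two applications of \eqref{eq:poincare} give $\EE|W(X)|^2\le P^2w_{j-3}$. By Euler's identity and isotropy,
\[
j\,\EE H(X)=\EE\langle X,W(X)\rangle+\tr A,\qquad\text{so}\qquad(\EE H(X))^2\le nP^2w_{j-3}.
\]
Since $\lfloor(j-3)/4\rfloor+1=\lfloor j/4\rfloor$ for even $j$, the bound \eqref{eq:wj} follows by induction.

Now let $H(x)=|x|^lY(x/|x|)$. As $H$ is harmonic, it belongs to the $l$-th Gaussian chaos, and $|\nabla^lH|^2=l!\,\EE H(G)^2=l!\,\EE R^{2l}$. Thus, by \eqref{eq:polar},
\[
\int\rho^{2l}Y^2\,d\mu\le l!\,w_l.
\]
On $\{\rho\ge1/2\}$ we have $1+\rho^{2p}\le C4^l\rho^{2l}$. On the complement we use $Y^2\le d_l$ and Lemma~\ref{lem:apriori}, which bound its contribution by $Cn^{L+2}\exp(-n^{1/5})\le1$.
\end{proof}

Isotropy implies $\int\rho^2Y\,d\mu=0$ for every harmonic $Y$ of degree two. Hence Lemma~\ref{lem:moments} and the Cauchy--Schwarz inequality give, for $2\le l\le L$,
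\begin{equation}\label{eq:proj}
\|\pi_lg\|_2^2\le M_l,\qquad\|\pi_lg_2\|_2^2\le M_lD,\qquad\|\pi_2g\|_2^2\le2M_2v\lesssim v.
\end{equation}
Let $\mathcal L=\{6,10,14,\dots\}\cap[6,L]$. For $l\in\mathcal L$ we have $\lfloor l/4\rfloor=l/4-1/2$, and therefore
\begin{equation}\label{eq:sum}
\sum_{l\in\mathcal L}|\tau_l|M_l\le n^{-1/2}\sum_{l\ge6}\big(CL^{3/2}n^{-1/4}\log n\big)^l\lesssim n^{-2}.
\end{equation}

\subsection{High degrees}
We extend functions on $\Sp^{n-1}$ to $\RR^n\setminus\{0\}$ homogeneously of degree zero. For $s>0$ and even $f,f'\in L_2(\sigma)$, define
\[
B_s(f,f')=\EE\big[f(G)f'(G')e^{is\langle G,G'\rangle}\big]=\iint k_s(\langle\theta,\theta'\rangle)f(\theta)f'(\theta')\,d\sigma(\theta)\,d\sigma(\theta'),
\]
where $k_s(t)=\EE\cos(s|G||G'|t)$. By the Funk--Hecke theorem, $B_s$ is diagonal with respect to spherical harmonics. We denote its multipliers by $b_l(s)$. In particular, $b_0(s)=(1+s^2)^{-n/2}$. The next lemma is a variant of the Fourier representation of the $L_p$-cosine transform (see \cite{Koldobsky}).

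\begin{lemma}\label{lem:fourier}
There exists $0<\alpha\le Cn$ such that, for every even $l\ge2$, the function $b_l$ has the sign of $\tau_l$ and $\tau_l=\alpha\int_0^\infty b_l(s)s^{-p-1}ds$. Consequently,
\begin{equation}\label{eq:rep}
Q(f,f')=\alpha\int_0^\infty\Big(B_s(f,f')-b_0(s)\int f\,d\sigma\int f'\,d\sigma\Big)\frac{ds}{s^{p+1}}.
\end{equation}
\end{lemma}
\begin{proof}
Let $Y$ be a spherical harmonic of degree $l$ with $\|Y\|_2=1$, and let $H(x)=|x|^lY(x)$. In $b_l(s)=B_s(Y,Y)$ we insert
\[
Y(x)=\frac{H(x)}{2^{l/2}\Gamma(l/2)}\int_0^\infty t^{l/2-1}e^{-t|x|^2/2}\,dt
\]
and use Hecke's identity,
\[
\EE\big[H(G)e^{-t|G|^2/2+is\langle G,y\rangle}\big]=(is)^l(1+t)^{-n/2-l}H(y)\,e^{-s^2|y|^2/(2+2t)}.
\]
Integration in $y$ then gives, with $\mathrm B$ denoting the beta function,
\[
b_l(s)=\frac{(-1)^{l/2}s^l}{\mathrm B(\frac n2,\frac l2)}\int_0^\infty t^{l/2-1}(1+t)^{-l/2}(1+t+s^2)^{-(n+l)/2}\,dt.
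\]
This shows the claim about the sign. Integrating first in $s$ and then in $t$, we find
\[
\int_0^\infty b_l(s)\frac{ds}{s^{p+1}}=(-1)^{l/2}\,\frac{\mathrm B(\frac{l-p}2,\frac{n+p}2)\,\mathrm B(\frac l2,\frac{n+p}2)}{2\,\mathrm B(\frac n2,\frac l2)}=\frac{\tau_l}{\alpha},\qquad\alpha=\frac{\Gamma(\frac n2)}{\Gamma(1-\frac p2)\Gamma(\frac{n+p}2)}.
\]
Here $\alpha\le Cn^{-p/2}\le Cn$. Since $\alpha\int_0^\infty|b_l(s)|s^{-p-1}ds=|\tau_l|\le1$, we may interchange summation over $l$ and integration, which proves \eqref{eq:rep}.
\end{proof}

The decay of $B_s$ comes from the sharp constant in the Hausdorff--Young inequality, much as in the bounds for densities of sums in \cite{BC}.

\begin{lemma}\label{lem:HY}
Suppose that $f,f'$ are even and $|f|,|f'|\le C_0^n$, where $C_0\ge2$ depends only on $p$. Put $w=\|f\|_1\|f'\|_1$ and $s_1=eC_0^2/\sqrt{10}$. Then
\begin{equation}\label{eq:decay}
|B_s(f,f')|\le\max\{w,w^{0.9}\}\cdot\begin{cases}e^{-cns^2},&s\le s_1,\\ e^{-n/20}(s_1/s)^{n/10},&s\ge s_1.\end{cases}
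\end{equation}
Moreover, if $w\le1$, then $|Q(f,f')|\le Cn^3w^{0.9}$.
\end{lemma}
\begin{proof}
Let $F,F'$ be the products of $f,f'$ with the standard Gaussian density. Then $B_s(f,f')=\int\widehat F(sy)F'(y)\,dy$, where $\widehat F(y)=\int F(x)e^{i\langle x,y\rangle}dx$. For $q\ge2$ and $q'=q/(q-1)$, Beckner's inequality~\cite{Beckner} states that
\[
\|\widehat F\|_{L_q(\RR^n)}\le(2\pi)^{n/q}\big({q'}^{1/q'}q^{-1/q}\big)^{n/2}\|F\|_{L_{q'}(\RR^n)}.
\]
We have ${q'}^{1/q'}\le e^{1/q}$ and $\|F\|_{L_{q'}(\RR^n)}\le\|f\|_1^{1-1/q}(C_0/\sqrt{2\pi})^{n/q}$, and similarly for $F'$. H\"older's inequality therefore yields
\[
|B_s(f,f')|\le\Big(\frac{eC_0^4}{qs^2}\Big)^{n/(2q)}w^{1-1/q}.
\]
The choice $q=10\max\{1,s_1^2/s^2\}$ gives \eqref{eq:decay}.

For the last claim, note that both $k_s(t)$ and $b_0(s)$ lie in $[1-n^2s^2/2,1]$. So the bracket in \eqref{eq:rep} is at most $n^2s^2w$ in absolute value. We use this bound for $s\le s_1$. For $s\ge s_1$, we use \eqref{eq:decay} and the formula for $b_0$.
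\end{proof}

\begin{proposition}\label{prop:trunc}
We have
\[
Q(g)\ge-|\tau_2|\,\|\pi_2g\|_2^2-\sum_{l\in\mathcal L}|\tau_l|\,\|\pi_lg\|_2^2-n^{-30}.
\]
\end{proposition}
\begin{proof}
We split the integral in \eqref{eq:rep}, with $f=f'=g$, at $s_0=n^{-1/2}\log n$. By Lemma~\ref{lem:apriori} and \eqref{eq:decay}, the range $s\ge s_0$ contributes at most $n^C\exp(-c(\log n)^2)$ in absolute value. For $s\le s_0$, we write the bracket as
\[
\sum_{2\le l<L}b_l(s)\|\pi_lg\|_2^2+S(s),\qquad S(s)=\sum_{l\ge L}b_l(s)\|\pi_lg\|_2^2.
\]
By Lemma~\ref{lem:fourier}, the term of degree $l<L$ contributes a non-negative amount if $4$ divides $l$, and at least $-|\tau_l|\|\pi_lg\|_2^2$ otherwise. It remains to estimate $S(s)$.

Let $\omega$ be the law of one coordinate under $\sigma$, and let $U_0,U_1,\dots$ be the orthonormal polynomials of $\omega$ with $U_l(1)>0$. For a function $u$ on $[-1,1]$, put
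\[
J(u)=\iint u(\langle\theta,\theta'\rangle)\,g(\theta)g(\theta')\,d\sigma(\theta)\,d\sigma(\theta').
\]
The addition formula gives $J(U_l)=d_l^{-1/2}\|\pi_lg\|_2^2$. This vanishes for odd $l$ and is at most $C$ for $l=0$. For $2\le l\le L$, it is at most $(CL^{3/2}n^{-1/4}\log n)^l$ by \eqref{eq:proj}. Hence
\begin{equation}\label{eq:J}
|J(u)|\le C\|u\|_{L_2(\omega)}\qquad\text{for every polynomial $u$ of degree at most $L$.}
\end{equation}

By Taylor's theorem, $k_s$ is the sum of a polynomial of degree less than $L$ and a remainder $r_s$ with
\[
|r_s(t)|\le a_st^L,\qquad a_s=s^L(\EE|G|^L)^2/L!\le(2ens/L)^L.
\]
Let $\Pi$ be the orthogonal projection in $L_2(\omega)$ onto the polynomials of degree less than $L$. Then $S(s)=J(k_s-\Pi k_s)=J(r_s)-J(\Pi r_s)$. Since $g\ge0$, we have $|J(r_s)|\le a_sJ(t^L)$. Applying \eqref{eq:J} to $t^L$ and to $\Pi r_s$, and using $\|t^L\|_{L_2(\omega)}^2\le(2L/n)^L$, we obtain
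\[
|S(s)|\le Ca_s\|t^L\|_{L_2(\omega)}\le C\big(8s\sqrt{n/L}\big)^L\le Ce^{-L}(s/s_0)^L.
\]
Thus $S$ contributes at most $n^Ce^{-L}$ in absolute value. For large $n$, the two errors add up to less than $n^{-30}$.
\end{proof}

\subsection{The lower bound}

\begin{proposition}\label{prop:Q}
We have $-Q(g)\lesssim n^{-1.01}D$.
\end{proposition}
\begin{proof}
By \eqref{eq:proj} and Lemma~\ref{lem:v},
\begin{equation}\label{eq:deg2}
|\tau_2|\,\|\pi_2g\|_2^2\lesssim n^{-2}D.
\end{equation}
We distinguish three cases.

\emph{Case 1: $D\ge n^{-0.99}$.} By \eqref{eq:proj} and \eqref{eq:sum}, the sum in Proposition~\ref{prop:trunc} is $\lesssim n^{-2}$. Since $n^{-2}\le n^{-1.01}D$, the claim follows.

\emph{Case 2: $n^{-20}\le D<n^{-0.99}$.} Let $q=n^{0.02}$ and $q'=q/(q-1)\le 2$. There is a number $\beta$ such that
\[
\|g_1-\beta\|_{q'}^2\le CnD.
\]
Indeed, if $D\le1/n$, we can take $\beta=1/Z$ by Lemma~\ref{lem:overlap}. If $D>1/n$, we take $\beta=0$. Then $\log(1/Z)\le Cq$ by \eqref{eq:overlap}, so \eqref{eq:g12} gives $\|g_1\|_{q'}\le\|g_1\|_1^{1-1/q}\|g_1\|_\infty^{1/q}\le C$.

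Every spherical harmonic $Y$ of degree $l$ satisfies $\|Y\|_q\le q^{l/2}\|Y\|_2$. This follows from Gaussian hypercontractivity~\cite{Nelson}, applied to $|x|^lY(x)$, because the $L_q$-norm of $|G|^l$ is at least its $L_2$-norm. By duality, $\|\pi_lg_1\|_2^2\le Cq^lnD$ for $l\ge1$. Together with \eqref{eq:proj} and \eqref{eq:sum}, this gives
\[
\sum_{l\in\mathcal L}|\tau_l|\,\|\pi_lg\|_2^2\le CnD\sum_{l\ge6}\Big(\frac{2Lq^2}{n}\Big)^{l/2}+2D\sum_{l\in\mathcal L}|\tau_l|M_l\lesssim n^{-1.88}D.
\]
As $n^{-30}\le n^{-10}D$, the claim follows from Proposition~\ref{prop:trunc}.

\emph{Case 3: $D<n^{-20}$.} Let $\eta=g_1-1/Z$, so that $\|\eta\|_2^2\le CnD$ by Lemma~\ref{lem:overlap}. Since constants lie in the kernel of $Q$,
\[
Q(g)=Q(\eta)+Q(2\eta+g_2,g_2).
\]
By \eqref{eq:g12}, $\|\pi_2g_2\|_2^2\le d_2\|g_2\|_1^2\le Cn^2D^2$. Using $\pi_2\eta=\pi_2g-\pi_2g_2$ and \eqref{eq:deg2}, we get
\[
-Q(\eta)\le|\tau_2|\,\|\pi_2\eta\|_2^2+|\tau_6|\,\|\eta\|_2^2\lesssim n^{-2}D.
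\]
The functions $2\eta+g_2$ and $g_2$ are bounded by $C^n$. Their $L_1$-norms are at most $C\sqrt{nD}$ and $CD$, respectively. By Lemma~\ref{lem:HY},
\[
|Q(2\eta+g_2,g_2)|\le Cn^{3.45}D^{1.35}\le Cn^{-3}D,
\]
which completes the proof.
\end{proof}

\section{Proof of Theorems~\ref{mthm:BP6}, \ref{mthm:incl} and \ref{mthm:stab}}

We now combine the estimates of the previous sections.

\begin{proof}[Proof of Theorem~\ref{mthm:stab}]
As explained in Section~\ref{sec:basic}, we may assume that $K$ is isotropic. Let $\lambda=\max h/N$. If $\lambda\ge2$, the claim follows from \eqref{eq:Z}. Otherwise, \eqref{eq:hyp} holds with $\varepsilon=\max\{\lambda-1,0\}$. Propositions~\ref{prop:basic} and \ref{prop:Q} and Lemma~\ref{lem:v} then give
\[
\Gamma+v\le C\varepsilon+C(\log n)^Cn^{-1.01}D.
\]
Inserting this into Proposition~\ref{prop:gain}, we obtain
\[
D\le C\varepsilon\,n\log n+C(\log n)^Cn^{-0.01}D.
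\]
For large $n$, the last term is at most $D/2$. Hence $D\le C\varepsilon\,n\log n$, and Lemma~\ref{lem:overlap} yields
\[
\delta(K)^2\le C\varepsilon\,n^2\log n.
\]
If $\lambda>1$, this is the desired inequality. If $\lambda\le1$, it shows that $\delta(K)=0$. Then $K=B^n$ and $\lambda=1$, so the inequality holds in this case too.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{mthm:BP6} and \ref{mthm:incl}]
The inclusion $\widehat\Phi K\subseteq K^\circ$ is equivalent to $h_K\rho_{\widehat\Phi K}\le1$. By Theorem~\ref{mthm:stab}, it forces $K=E_K$. Conversely, an admissible ellipsoid is a linear image of $B^n$ (a complex linear image in the complex cases), and so it satisfies $\widehat\Phi K=K^\circ$. This proves Theorem~\ref{mthm:incl}.

For $\Phi=\I$, we have
\[
h_K(u)\,\rho_{\widehat\Phi K}(u)=\frac{\kappa_n}{\kappa_{n-1}}\cdot\frac{h_K(u)\,V_{n-1}(K\cap u^\perp)}{V_n(K)}.
\]
By Theorem~\ref{mthm:incl}, the maximum of this function exceeds $1$ unless $K$ is an ellipsoid, and for ellipsoids the function is identically $1$. This is Theorem~\ref{mthm:BP6}.
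\end{proof}

\begin{thebibliography}{99}

\bibitem{APPS} R.~Adamczak, G.~Paouris, P.~Pivovarov, P.~Simanjuntak, \emph{From intersection bodies to dual centroid bodies: a stochastic approach to isoperimetry}, arXiv:2211.16263.

\bibitem{ANRY} M.~A.~Alfonseca, F.~Nazarov, D.~Ryabogin, V.~Yaskin, \emph{A solution to the fifth and the eighth Busemann--Petty problems in a small neighborhood of the Euclidean ball}, Adv. Math. \textbf{390} (2021).

\bibitem{BL} D.~Bakry, M.~Ledoux, \emph{L\'evy--Gromov's isoperimetric inequality for an infinite dimensional diffusion generator}, Invent. Math. \textbf{123} (1996), 259--281.

\bibitem{Beckner} W.~Beckner, \emph{Inequalities in Fourier analysis}, Ann. of Math. \textbf{102} (1975), 159--182.

\bibitem{Berck} G.~Berck, \emph{Convexity of $L_p$-intersection bodies}, Adv. Math. \textbf{222} (2009), 920--936.

\bibitem{BKL} P.~Bizeul, B.~Klartag, J.~Lehec, \emph{Presenting a proof of the Kannan--Lov\'asz--Simonovits conjecture}, arXiv:2610.05474.

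\bibitem{BC} S.~G.~Bobkov, G.~P.~Chistyakov, \emph{Bounds on the maximum of the density for sums of independent random variables}, J. Math. Sci. \textbf{199} (2014), 100--106.

\bibitem{BGL} S.~G.~Bobkov, I.~Gentil, M.~Ledoux, \emph{Hypercontractivity of Hamilton--Jacobi equations}, J. Math. Pures Appl. \textbf{80} (2001), 669--696.

\bibitem{BP} H.~Busemann, C.~M.~Petty, \emph{Problems on convex bodies}, Math. Scand. \textbf{4} (1956), 88--94.

\bibitem{EH} S.~Ellmeyer, G.~C.~Hofst\"atter, \emph{Complex $L_p$-intersection bodies}, arXiv:2304.00794.

\bibitem{Groemer} H.~Groemer, \emph{Geometric applications of Fourier series and spherical harmonics}, Cambridge University Press, 1996.

\bibitem{GM} M.~Gromov, V.~D.~Milman, \emph{A topological application of the isoperimetric inequality}, Amer. J. Math. \textbf{105} (1983), 843--854.

\bibitem{Haberl} C.~Haberl, \emph{$L_p$ intersection bodies}, Adv. Math. \textbf{217} (2008), 2599--2624.

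\bibitem{JLV} H.~Jiang, Y.~T.~Lee, S.~S.~Vempala, \emph{A generalized central limit conjecture for convex bodies}, arXiv:1909.13127.

\bibitem{Klartag} B.~Klartag, \emph{Logarithmic bounds for isoperimetry and slices of convex sets}, Ars Inven. Anal. (2023), Paper No.~4.

\bibitem{KL} B.~Klartag, J.~Lehec, \emph{Affirmative resolution of Bourgain's slicing problem using Guan's bound}, Geom. Funct. Anal. \textbf{35} (2025).

\bibitem{Koldobsky} A.~Koldobsky, \emph{Fourier analysis in convex geometry}, American Mathematical Society, 2005.

\bibitem{KPZ} A.~Koldobsky, G.~Paouris, M.~Zymonopoulou, \emph{Complex intersection bodies}, J. Lond. Math. Soc. \textbf{88} (2013), 538--562.

\bibitem{Lutwak1988} E.~Lutwak, \emph{Intersection bodies and dual mixed volumes}, Adv. Math. \textbf{71} (1988), 232--261.

\bibitem{Lutwak1993} E.~Lutwak, \emph{A minimax inequality for inscribed cones}, J. Math. Anal. Appl. \textbf{176} (1993), 148--155.

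\bibitem{LZ} E.~Lutwak, G.~Zhang, \emph{Blaschke--Santal\'o inequalities}, J. Differential Geom. \textbf{47} (1997), 1--16.

\bibitem{MM} H.~Martini, Z.~Mustafaev, \emph{Estimates on inner and outer radii of unit balls in normed spaces}, Colloq. Math. \textbf{123} (2011), 211--217.

\bibitem{Nelson} E.~Nelson, \emph{The free Markoff field}, J. Funct. Anal. \textbf{12} (1973), 211--227.

\bibitem{RTYZ} D.~Ryabogin, K.~Tatarko, V.~Yaskin, A.~Zvavitch, work on the sixth and eighth Busemann--Petty problems in dimension three (2026), as reported in \cite[Sec.~1.1]{Shao8}.

\bibitem{Shao5} S.~Shao, \emph{Central sections, polarity, and the fifth problem of Busemann and Petty}, arXiv:2612.41854.

\bibitem{Shao8} S.~Shao, \emph{Affine entropy and the eighth problem of Busemann and Petty}, arXiv:2612.41857.

\bibitem{Thompson} A.~C.~Thompson, \emph{Minkowski geometry}, Cambridge University Press, 1996.

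\end{thebibliography}

\end{document}
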